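\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{stat}{Statement}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Spiral minimizers and a double logarithmic law]{Spiral minimizers and a double logarithmic law for singularities of sub-Riemannian geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how singular a sub-Riemannian length minimizer can be at a point. We prove that in every smooth sub-Riemannian manifold, at every point of every minimizer, the total change of the mean direction between the scales $1$ and $r$ is at most $C(\log\log(1/r))^p$, where $p$ depends only on the rank and the step. This follows from a bound on the set of scales at which the minimizer deviates from a straight line by a given amount. We then show that the double logarithm cannot be removed. A free Carnot group of rank $2$ and sufficiently large step contains a minimizer which is a spiral, making about $c\log\log(1/r)$ turns between the distances $1$ and $r$ from its center. Thus spirals, unlike corners, can minimize length.
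\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a smooth manifold endowed with a bracket generating distribution $\mathcal D$ of rank $m$ and with a Euclidean structure on its fibers. If $X_1,\dots,X_m$ is a local orthonormal frame of $\mathcal D$, then a horizontal curve satisfies $\dot\gamma=\sum u_iX_i(\gamma)$, and $u=(u_1,\dots,u_m)$ is called its \emph{control}. A \emph{minimizer} is a horizontal curve which is shortest among those with the same endpoints. Unless stated otherwise, minimizers are parameterized by arclength, so that $|u|=1$. Our aim is to describe how badly $u$ can behave near a given moment of time.

Every minimizer is the projection of a normal or an abnormal Pontryagin extremal. Normal extremals are smooth and have a rich local geometry: Zelenko and Li \cite{ZL} constructed canonical moving frames and a complete system of curvature invariants for their Jacobi curves with given Young diagram. Their paper closes with the conjecture that the extremal trajectories of a sub-Riemannian metric cannot all be abnormal, which is now a consequence of \cite{Agr}. However, some minimizers have no normal lift \cite{Mon,LS}. This theory does not apply to them, and their local structure is a basic problem of the subject.

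Let us recall what is known. Extending the work of Leonardi and Monti \cite{LM}, Hakavuori and Le Donne \cite{HL1} proved that minimizers have no corners. Monti, Pigati and Vittone \cite{MPV} showed that at every point at least one blow-up of a minimizer is a line. Sufficiently many times iterated blow-ups are lines \cite{HL2}, and controls are H\"older continuous in the integral sense \cite{LZ}. Minimizers are $C^1$ in rank $2$ and step at most $4$ \cite{BCJPS}, and in analytic manifolds of dimension $3$ \cite{BFPR}. In the opposite direction, nonsmooth minimizers were found in \cite{CJ,RSS}, and minimizers with merely H\"older controls in \cite{CLN}. All these examples are $C^1$, and the question of $C^1$ regularity is listed as open in \cite{RSS,CLN}.

Once corners are excluded, the natural candidates for a singularity are spirals. Abnormal spirals do exist \cite{Hak}. The theorem of \cite{MPV} rules out the logarithmic spiral as a minimizer, but it says nothing about spirals which turn slowly. Monti and Socionovo \cite{MS} proved that spirals do not minimize length in analytic structures of rank $2$ satisfying a commutativity condition.

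In the present paper we find the rate at which a minimizer can turn, up to an exponent. Among the first $N$ dyadic scales around any point, at most $C(\log N)^p$ show a definite deviation from a line, and the deviations at all these scales add up to at most $C(\log N)^p$ (Theorem \ref{th1}). This holds for all minimizers of all smooth structures. On the other hand, there is a minimizing spiral which turns through an angle of order $\log N$ over these scales (Theorem \ref{th2}). So the result of \cite{MS} is false without the commutativity condition, and minimizers need not be differentiable, even in Carnot groups.

The proof of Theorem \ref{th1} uses the method of cutting a curve and correcting its endpoint by commutators, which is due to \cite{LM,HL1,MPV,HL2}. We replace the passage to blow-ups in these papers by a counting argument, with induction on the number of directions in which the curve is thick.

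In the proof of Theorem \ref{th2} we penalize competitors by integrals of squares. This device goes back to \cite{Mon,LS} and is used in \cite{CJ,RSS,CLN}. An estimate of the type of Lemma \ref{peak}, and calibrations depending on the competitor, appear in \cite{CLN}, where the use of repeated primitives of a constraint is also announced. Lifting solutions of polynomial differential equations to free Carnot groups is the idea of \cite{Hak}, where the lifts are shown to be abnormal. Infinite geodesics which are not lines were known from \cite{HL2,BM}. Our spiral is made of such geodesics, joined at very sparse scales by an attracting polycycle.

\section{The main results}

\subsection{The scales at which a minimizer bends}
Let $\mathcal C$ be a compact subset of the domain of the frame $X_1,\dots,X_m$. Assume that the brackets of length at most $s$ span the tangent space at every point of $\mathcal C$, where $m,s\ge2$. No equiregularity is required. As in \cite{MPV}, we measure the deviation from a line by the excess.

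\begin{defin}
Let $\bar u_I$ be the mean value of the control over an interval $I$. The \emph{excess} of the curve on $I$ is
\[
\Exc(I)=\Bigl(\frac1{|I|}\int_I|u-\bar u_I|^2dt\Bigr)^{1/2}=\bigl(1-|\bar u_I|^2\bigr)^{1/2}.
\]
\end{defin}

\begin{theor}\label{th1}
Let $p=(m-1)(s-1)$. There is a constant $C$, depending only on the frame, $s$ and $\mathcal C$, with the following property. Take any minimizer contained in $\mathcal C$ and any intervals $I_0\supset I_1\supset\dots\supset I_N$ of its domain with $|I_j|=2^{-j}|I_0|$ and $|I_0|\le1$. Then for every $A\ge1$ the set
\[
\{j:\ \Exc(I_j)\ge2^{-A}\}
\]
can be covered by at most $C\log^p(2+N/A)$ intervals of length $A$. In particular,
\begin{equation}\label{sum}
\sum_{j=0}^N\Exc(I_j)\le C\log^p(2+N).
\end{equation}
\end{theor}

The intervals may shrink to a point from one side or from both sides.

\subsection{The minimizing spiral}
Denote by $F_{m,s}$ the free Carnot group of rank $m$ and step $s$, with orthonormal generators. A \emph{path} is a Lipschitz curve in $\R^m$. Every path $\eta$ has a horizontal lift $\hat\eta$ to $F_{m,s}$ which starts at the identity $e$ and has the same length $L(\eta)$. We identify $\R^2$ with $\mathbb C$.

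\begin{theor}\label{th2}
There exist an integer $s_0$, a constant $c>0$ and a real-analytic strictly decreasing function $\varphi:(0,1]\to\R$ with
\[
\varphi(r)=c\log\log(1/r)+O(1),\qquad \varphi'(r)\to-\infty\qquad(r\to0),
\]
such that the lift of the spiral $\gamma(r)=re^{i\varphi(r)}$, $0\le r\le1$, is the unique minimizer between its endpoints in $F_{m,s}$, for all $m\ge2$ and $s\ge s_0$.
\end{theor}

\begin{remark}
We do not claim that the exponent $p$ in Theorem \ref{th1} is optimal. Theorem \ref{th2} shows that in large step it cannot be less than $1$ (see section 5). We do not compute $s_0$. The center of the spiral is an endpoint of the minimizer.
\end{remark}

\subsection{Iterated integrals}
We collect some standard facts (see \cite{ABB} and \cite[Chapters 7 and 10]{FV}). Let $\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ be the Lie algebra of $F_{m,s}$. We write $d$ for the sub-Riemannian distance, $\Delta_\lambda$ for the dilations, and $|\cdot|$ for a Euclidean norm in exponential coordinates.

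The exponential coordinates of $\hat\eta$ are polynomials in the iterated integrals of $\eta$. The lifts of two paths have the same endpoint if and only if the iterated integrals of order at most $s$ of these paths coincide. Such paths will be called \emph{$s$-equivalent}. The least length of a path which is $s$-equivalent to $\eta$ is denoted by $\|\eta\|_s$. It is the distance between the endpoints of $\hat\eta$.

\begin{enumerate}
\item[(P1)] The distance $d(e,g)$ is comparable to $\sum|g_i|^{1/i}$, where $g_i\in\mathfrak g_i$ are the components of $\log g$. On compact sets $C^{-1}|g-g'|\le d(g,g')\le C|g-g'|^{1/s}$. The last inequality also holds locally, in coordinates, in any sub-Riemannian manifold of step at most $s$.
\item[(P2)] Consider a system $d\xi=\sum V_i(\xi)\,d\eta_i$ with smooth vector fields $V_i$. Two $s$-equivalent paths of small length at most $\ell$ drive it from the same point to points which differ by $O(\ell^{s+1})$ in coordinates, locally uniformly. This is Taylor's formula.
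\item[(P3)] Suppose that two paths are defined on the same interval, have length at most $R$, and differ pointwise by at most $\epsilon R$, where $\epsilon\le1$. Then the endpoints of their lifts are at distance at most $C\epsilon^{1/s}R$. Indeed, replacing one differential at a time and integrating by parts, one sees that their iterated integrals of order $i$ differ by $O(\epsilon R^i)$.
\end{enumerate}

\section{Proof of Theorem 1}

Let $\eta$ be a primitive of the control. It is a path of unit speed. The constants in this section depend only on the frame, $s$ and $\mathcal C$.

\subsection{Passage to the free group}
Minimality will be used only through the next lemma.

\begin{lemma}\label{almost}
If $|I|\le1$, then $|I|\le\|\eta|_I\|_s+C|I|^{1+1/s}$.
\end{lemma}

\begin{proof}
We may assume that $|I|$ is small. Take a shortest path which is $s$-equivalent to $\eta|_I$, and use its derivative as a control, starting from the initial point of the arc of the minimizer. By (P2) and (P1) the resulting curve ends at distance $O(|I|^{(s+1)/s})$ from the final point of that arc.
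\end{proof}

For $2\le k\le m+1$ let $h_k(I)$ be the least number $h$ such that $\eta(I)$ lies within distance $h$ of some affine subspace of dimension $k-1$. In particular $h_{m+1}=0$. Set
\[
\lambda_k(j)=\log_2\frac{|I_j|}{h_k(I_j)}\in[0,\infty],\qquad \mu_k(j)=\min\{\lambda_k(j),j\}.
\]

\begin{lemma}\label{excwidth}
$\Exc(I_j)\le C\,2^{-\mu_2(j)/(2s)}$.
\end{lemma}

\begin{proof}
Project $\eta|_{I_j}$ orthogonally to a line which realizes $h_2(I_j)$. The projection is $s$-equivalent to a segment of length at most $|\bar u_{I_j}||I_j|$. By (P3) and Lemma \ref{almost}, $1\le|\bar u_{I_j}|+C2^{-\mu_2(j)/s}$.
\end{proof}

\subsection{Shortening along a chain of scales}
Let $K$ be a large constant, depending only on $m$ and $s$, to be fixed in Lemma \ref{short}.

\begin{defin}
An \emph{$A$-chain with $q$ steps} is a sequence of indices $j_0>j_1>\dots>j_q$ such that
\[
j_0-j_i\ge s(j_0-j_{i-1})+KA,\qquad 1\le i\le q.
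\]
\end{defin}

\begin{lemma}\label{short}
Let $j_0>\dots>j_{s-1}$ be an $A$-chain, and put $J_i=I_{j_i}$ and $\beta=2^{-A-1}$. Let $\zeta:J_{s-1}\to\R^k$, $2\le k\le m$, be a path of speed at most $1$. Assume that for every $i$ and every affine hyperplane some point of $\zeta(J_i)$ is at distance at least $\beta|J_i|$ from this hyperplane. Then
\[
\|\zeta\|_s\le|J_{s-1}|-\beta^2|J_0|.
\]
\end{lemma}

\begin{proof}
Put $r_i=|J_i|$ and rescale so that $r_0=1$. Then $r_i\ge2^{KA}r_{i-1}^s$. In $F_{k,s}$ let $G^{i}=\exp(\mathfrak g_i\oplus\dots\oplus\mathfrak g_s)$. We modify $\zeta$ successively inside $J_0,J_1,\dots,J_{s-1}$. After stage $i$ the path will be $(i+1)$-equivalent to $\zeta$, and the length of its part corresponding to $J_i$ will be at most $r_i-2\beta^2+i\beta^2/s$.

At stage $0$ replace $\zeta|_{J_0}$ by its chord. Some point of $\zeta(J_0)$ is at distance at least $\beta$ from the line of the chord. So the chord has length at most $\sqrt{1-4\beta^2}\le1-2\beta^2$.

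Consider stage $i\ge1$. The increments over $J_{i-1}$ of the lifts of the current path and of $\zeta$ differ by an element of $G^{i+1}$ at distance at most $2r_{i-1}$ from $e$. Its component $Y\in\mathfrak g_{i+1}$ satisfies $|Y|\le Cr_{i-1}^s$. Since $G^{i+1}$ is central modulo $G^{i+2}$, the endpoints of the whole lifts differ by $\exp Y$ modulo $G^{i+2}$.

Start from an endpoint of $J_{i-1}$ and choose $k$ more times in $J_i$, one after another, so that each new point of $\zeta$ is at distance at least $\beta r_i$ from the affine span of the previous ones. These times lie outside $J_{i-1}$, because $\beta r_i>r_{i-1}$. Arrange all $k+1$ times as $t_0<\dots<t_k$ and put $x_l=\zeta(t_l)-\zeta(t_{l-1})$. The current path has the same increments $x_l$. We have $|x_l|\le r_i$ and $|\det(x_1,\dots,x_k)|\ge(\beta r_i)^k$. Since $\mathfrak g_{i+1}=[\mathfrak g_i,\mathfrak g_1]$, we can write
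\[
-Y=\sum_{l=1}^k[a_l,x_l],\qquad a_l\in\mathfrak g_i,\qquad |a_l|\le \frac{Cr_{i-1}^s}{\beta^kr_i}\le C2^{-KA}\beta^{-m}.
\]

Immediately before the $l$th piece of the path insert a shortest path whose lift ends at $\exp a_l$. Immediately after that piece insert the same path reversed. This conjugates the increment of the lift over the piece by $\exp a_l$, and so multiplies it by $\exp[a_l,x_l]$ modulo $G^{i+2}$. Hence the error $Y$ is cancelled. The added length is at most $C\sum|a_l|^{1/i}$, which is at most $\beta^2/s$ if $K$ is large. Stage $s-1$ gives the lemma.
\end{proof}

\begin{lemma}\label{thin}
There is a constant $K_1\ge1$ such that, for $2\le k\le m$, every $A$-chain $j_0>\dots>j_{s-1}$ on which $\lambda_k\le A$ satisfies
\[
\mu_{k+1}(j_{s-1})\le K_1(A+j_0-j_{s-1}).
\]
\end{lemma}

\begin{proof}
Keep the notation $J_i$ and $\beta$. Put $R=|J_{s-1}|$, $a=j_0-j_{s-1}$ and $\epsilon=h_{k+1}(J_{s-1})/R$. If $\epsilon>\beta2^{-a}$, the inequality is clear.

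Otherwise let $\zeta$ be the orthogonal projection of $\eta|_{J_{s-1}}$ to a $k$-dimensional affine subspace realizing $h_{k+1}(J_{s-1})$. We have $h_k(J_i)\ge2\beta|J_i|$, and the projection moves points by at most $\epsilon R\le\beta|J_0|$. So Lemma \ref{short} applies to $\zeta$. Together with (P3) and Lemma \ref{almost} it gives
\[
R\le R-\beta^22^{-a}R+CR\,2^{-\mu_{k+1}(j_{s-1})/s}.
\]
Taking logarithms we get the required inequality.
\end{proof}

\subsection{Counting the scales}
Put $\mathcal L=\log_2(2+N/A)$.

\begin{lemma}\label{comb}
A set of indices which contains no $A$-chain with $q\ge1$ steps can be covered by $C_q\mathcal L^{q-1}$ intervals of length $A$.
\end{lemma}

\begin{proof}
For $q=1$ the set has diameter less than $KA$. Let $q>1$ and let $j_*$ be the least element of the set. The set is covered by $[j_*,j_*+2KA]$ and by $C\mathcal L$ intervals of the form
\[
\bigl[j_*+D,\ j_*+D+D/(2s)\bigr],\qquad D\ge2KA.
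\]
A chain with $q-1$ steps in one of the latter intervals could be continued by $j_*$, since $D\ge s\cdot D/(2s)+KA$. So the induction hypothesis applies to the part of the set in each of them.
\end{proof}

\begin{prop}\label{count}
Let $2\le k\le m+1$ and $p_k=(m+1-k)(s-1)$. For every $A\ge1$ the set $\{j:\mu_k(j)\le A\}$ can be covered by $C\mathcal L^{p_k}$ intervals of length $A$.
\end{prop}

\begin{proof}
We use descending induction on $k$. For $k=m+1$ the set lies in $[0,A]$. For $k\le m$ it suffices to cover the set $E=\{j:\lambda_k(j)\le A\}$.

The indices with $\mu_{k+1}\le8K_1A$ are taken care of by the induction hypothesis. Since $\mu_{k+1}\le N$, the rest of $E$ splits into at most $C\mathcal L$ sets
\[
E_D=\{j\in E:\ D/2<\mu_{k+1}(j)\le D\},\qquad D=2^l\cdot8K_1A,\quad l\ge1.
\]
By the induction hypothesis, applied with $D$ in place of $A$, the set $E_D$ is covered by $C\mathcal L^{p_{k+1}}$ intervals of length $D/(8K_1)$. The part of $E_D$ in one such interval contains no $A$-chain with $s-1$ steps, because Lemma \ref{thin} would give $\mu_{k+1}(j_{s-1})\le D/4$. By Lemma \ref{comb} this part is covered by $C\mathcal L^{s-2}$ intervals of length $A$. Altogether we have used $C\mathcal L^{1+p_{k+1}+s-2}=C\mathcal L^{p_k}$ intervals.
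\end{proof}

\subsection{Final steps of the proof of Theorem \ref{th1}}
If $\Exc(I_j)\ge2^{-A}$, then $\mu_2(j)\le CA$ by Lemma \ref{excwidth}. So the first assertion follows from Proposition \ref{count} with $k=2$. In particular, the number of such indices is at most $CA\log^p(2+N)$. Multiplying by $2^{1-A}$ and summing over the integers $A\ge1$ we get \eqref{sum}. \qed

\section{Proof of Theorem 2}

The proof has three parts. We first exhibit rays in $F_{2,15}$ which change direction once and minimize length. Then we construct a spiral which at every scale is very close to one of these rays and satisfies a polynomial constraint. Finally we show that in a free group of larger step this constraint forces every competitor to follow the spiral, except near the center.

In this section paths lie in $\mathbb C$ and start at $0$, and $z=x+iy=re^{i\varphi}$. Competitors $\eta$ are parameterized by arclength $t\in[0,L]$. We put $G=F_{2,15}$ and
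\[
B(\eta)=\{t:\ \dot r(t)<1/2\}.
\]
If $|B(\eta)|\le b$, then
\begin{equation}\label{clock}
r(t')-r(t)\ge\tfrac12(t'-t)-\tfrac32b\qquad\text{for }t\le t'.
\end{equation}

\subsection{Observables}
An \emph{observable} is a polynomial $Z$ in the iterated integrals of a path, regarded as a function of time along the path. If $Z$ and $Z'$ are observables, so is $\int Z\,dZ'$. Each observable takes equal final values on $s$-equivalent paths when $s$ is large enough, and the least such $s$ is its \emph{order}.

We call $Z$ \emph{null} for a given path if it vanishes identically along this path. Then $ZZ'$ and $\int Z\,dZ'$ are null too. A null observable vanishes at both ends of any path which is $s$-equivalent to the given one, provided that $s$ is at least its order.

\begin{lemma}\label{peak}
Let $v\ge0$ be $\Lambda$-Lipschitz on $[0,L]$, with $v(0)=0$. Let $|f|\le1$, and let $f\ge1/2$ outside a set of measure at most $b$. Assume that $C_0^{-1}v^\nu\le Z\le C_0v^\nu$ and $\int Zf\,dt\le C_0\Lambda^\nu b^{\nu+1}$, where $\nu\ge1$. Then
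\[
\max v\le C\Lambda b,\qquad\int v^\nu dt\le C\Lambda^\nu b^{\nu+1},
\]
where $C$ depends only on $C_0$ and $\nu$.
\end{lemma}

\begin{proof}
Let $H=\max v$. Splitting the integral according to the size of $f$, we get $\int v^\nu dt\le C(\Lambda^\nu b^{\nu+1}+bH^\nu)$. On the other hand $v\ge H/2$ on an interval of length $H/(2\Lambda)$. Hence $H^{\nu+1}\le C((\Lambda b)^{\nu+1}+\Lambda bH^\nu)$, and both estimates follow.
\end{proof}

\subsection{The model rays}
Given $\delta>0$, we call a \emph{kink} the path
\begin{equation}\label{kink}
\sigma\mapsto\sigma+\frac{i\delta\sigma}{\sqrt{1+\sigma^2}},\qquad\sigma\ge0,
\end{equation}
and any of its images under rotations and dilations of $\mathbb C$. The direction of a kink changes by the angle $\arctan\delta$.

\begin{prop}\label{ray}
There are absolute constants $\delta_0,c>0$ such that for $\delta\le\delta_0$ the following holds. If $\eta$ is $15$-equivalent to an initial arc $\omega$ of a kink, then
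\[
L(\eta)\ge L(\omega)+c|B(\eta)|.
\]
\end{prop}

\begin{proof}
We may assume that $\omega$ is the arc $0\le\sigma\le a$ of \eqref{kink}. All constants below are independent of $a$ and $\delta$. Put $X=y/\delta$, $B_0=\{t:\dot x<0.99\}$ and $b=|B_0|$. We have $x(t)\ge0.99t-2b$ and $|y(t)|\le0.15t+b$. Hence $B(\eta)\subset B_0\cup[0,20b]$, and it suffices to prove that $L\ge L(\omega)+b/400$. So we may suppose that $L\le L(\omega)+b/200$.

{\bf 1. A priori bounds.} The number $L-a=\int(1-\dot x)\,dt$ is at least $b/100$, and it is also at least $\frac12\int\dot y^2dt$. Since $L(\omega)-a\le\delta^2/2$, we obtain
\[
b\le100\delta^2,\qquad\int\dot X^2dt\le2.
\]
The integral $\int(1-X^2)^2dx$ has the same value on $\eta$ as on $\omega$, where it is at most $1$. So, with $H=\max|X|$,
\[
\int(1-X^2)^2dt\le C(1+bH^4).
\]
By the Cauchy--Schwarz inequality, $|X|$ needs time at least $H^2/8$ to grow from $H/2$ to $H$. If $H\ge4$, the left-hand side is therefore at least $cH^6$. Consequently
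\begin{equation}\label{apriori}
|X|\le C,\qquad\int(1-X^2)^2dt\le C.
\end{equation}

{\bf 2. A null observable.} Define
\[
\theta=\int(1-X^2)\,dx,\qquad Y=1-\int X\,d\theta,\qquad Q=X-\int Y\,d\theta.
\]
On $\omega$ we have $\theta=\arctan\sigma$, $X=\sin\theta$, $Y=\cos\theta$ and $Q=0$. The observable $\int Q^2dx$ has order at most $15$, so its final value on $\eta$ is zero.

Along $\eta$ put $E=(Y+i(X-Q))e^{-i\theta}$ and $\mu=\int|Q|\,|d\theta|$. Then $E(0)=1$ and $dE=-Qe^{-i\theta}d\theta$. So the total variation of $E$ is $\mu$, and $|Y|\le1+\mu$. It follows that $Q$ is $\Lambda$-Lipschitz with $\Lambda=1/\delta+C(1+\mu)$. Lemma \ref{peak} with $\nu=2$ and $f=\dot x$ gives $\max|Q|\le C\Lambda b$ and $\int Q^2dt\le C\Lambda^2b^3$. By \eqref{apriori}, $\mu\le C\Lambda b^{3/2}$. For small $\delta$ this implies
\begin{equation}\label{mu}
\mu\le Cb^{3/2}/\delta\le Cb,\qquad\max|Q|\le C\delta.
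\end{equation}

Thus $X=Q+\operatorname{Im}(Ee^{i\theta})=\sin\theta+O(\delta)$. In particular $1-X^2\ge1/4$ whenever $\cos^2\theta\ge1/2$. Since $\int|1-X^2|\,|d\theta|\le C$ by \eqref{apriori}, the function $\theta$ is bounded by an absolute constant.

Let $\Psi$ be a $C^1$ function with $|\Psi'|\le C$. Differentiating
\[
\int_0^{\theta(t)}\Psi\bigl(\operatorname{Im}(E(t)e^{i\vartheta})\bigr)\,d\vartheta
\]
with respect to $t$, and using $\theta(L)=\arctan a$, we get
\begin{equation}\label{moment}
\int_\eta\Psi(X)\,d\theta=\int_0^{\arctan a}\Psi(\sin\vartheta)\,d\vartheta+O(\mu)=\int_\omega\Psi(X)\,d\theta+O(b).
\end{equation}

{\bf 3. Calibration.} Put $g=(1-X^2)_+^{3/2}$ and
\[
\alpha=\frac{dx+\delta g\,dy}{\sqrt{1+\delta^2g^2}}.
\]
This form has norm $1$. On $\omega$ we have $dy=\delta g\,dx$, so $\int_\omega\alpha=L(\omega)$. The term of $\alpha$ containing $dy$ is exact. The other term equals $dx-\delta^2\Psi(X)\,d\theta$, where $\Psi$ is the product of $(1-X^2)_+^2$ and a smooth function of $\delta^2(1-X^2)_+^3$. By \eqref{moment}, $\int_\eta\alpha=L(\omega)+O(\delta^2b)$.

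Finally $\alpha(\dot\eta)\le1$ everywhere and $\alpha(\dot\eta)\le0.99+\delta$ on $B_0$. Therefore $L\ge L(\omega)+b/400$ for small $\delta$.
\end{proof}

\subsection{Construction of the spiral}
Fix a large odd integer $n$ and put $\delta=\tan(\pi/n)\le\delta_0$. Here and below, lifts are taken to $G$ unless another group is named.

\begin{prop}\label{spiral}
There exist a real-analytic function $\varphi$ on $(0,1]$, a homogeneous polynomial $P$ on $G$ of degree $N\ge2$, and constants $\kappa,c,C>0$ such that the path $\gamma(r)=re^{i\varphi(r)}$ has the following properties.
\begin{enumerate}
\item[(a)] $\varphi(r)=\frac\pi n\log_2\log(1/r)+O(1)$ as $r\to0$, and $\varphi'(r)\le-cr^{-1/4}$. The angle $\psi=\arctan(r\varphi')$ satisfies $|\psi|\le\pi/6$ and $|r\psi'|\le C$.
\item[(b)] $P$ vanishes on $\hat\gamma$. The arcs $\Delta_{1/R}\hat\gamma([R/4,2R])$, $0<R\le1/2$, lie in one compact subset $\mathcal K$ of the open set $O\subset G$ where $d(r^2)$ and $dP$ are independent on the horizontal distribution.
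\item[(c)] If $0<\rho\le1$ and $\eta$ is $15$-equivalent to $\gamma|_{[0,\rho]}$, then
\[
L(\eta)\ge L(\gamma|_{[0,\rho]})+c|B(\eta)|-C\rho^{1+\kappa}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
{\bf 1. The reduced space.} The observables
\[
m_i=\int r^{2i}d\varphi=\int r^{2i-2}(x\,dy-y\,dx),\qquad i=1,2,
\]
are homogeneous polynomials on $G$ of degree $2i$. Put $q_i=m_i/r^{2i}$ and consider the space $\mathcal Y=(\R/\pi\mathbb Z)\times\R^2$ with coordinates $(\varphi,q_1,q_2)$. A path parameterized by $r$ defines a \emph{reduced curve} in $\mathcal Y$. Its velocity with respect to $\log r$ is
\begin{equation}\label{reduced}
V_0+U\partial,\qquad V_0=(0,-2q_1,-4q_2),\quad\partial=(1,1,1),\quad U=r\varphi'.
\end{equation}
By a \emph{polynomial on $\mathcal Y$} we mean a polynomial in $\cos2\varphi,\sin2\varphi,q_1,q_2$.

Let $\beta_j=j\pi/n$. Rotate \eqref{kink} by $\beta_j$ and use the parameter $w=(1+\sigma^2)^{-1/2}$. Then
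\begin{equation}\label{param}
\tan(\varphi-\beta_j)=\delta w,\qquad r^2=\frac{(1-w^2)(1+\delta^2w^2)}{w^2}.
\end{equation}
Integrating from $w=1$ we find
\[
m_1=-\delta\frac{(1-w)^2}{w},\qquad
m_2=-\delta\frac{(1-w)^3\bigl(1+3w+\delta^2w^2(3+w)\bigr)}{3w^3},
\]
and hence
\begin{equation}\label{graph}
q_1=-\frac{\delta w(1-w)}{(1+w)(1+\delta^2w^2)},\qquad
q_2=q_1\Bigl(\frac13+\frac{2w(1+\delta^2w)}{3(1+w)(1+\delta^2w^2)}\Bigr).
\end{equation}

Let $\Gamma_j\subset\mathcal Y$ be the graph over the $\varphi$-circle given by these formulas, with $w=\tan(\varphi-\beta_j)/\delta\in\R\cup\{\infty\}$, $w\ne-1$. It is the zero set of a polynomial on $\mathcal Y$. Its arc $0\le w\le1$ is denoted by $C_j$ and joins the points $p_j=(\beta_j,0,0)$ and $p_{j+1}$. The $n$ arcs $C_j$ form a closed curve $\Gamma$. The slopes $(dq_1/d\varphi,dq_2/d\varphi)$ of $C_j$ are
\begin{equation}\label{slopes}
(-1,-1/3)\ \text{ at }p_j,\qquad(1/2,1/3)\ \text{ at }p_{j+1}.
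\end{equation}

We claim that $\Gamma_j\cap\Gamma=C_j$. On $\Gamma$ we have $-\delta/5<q_1\le0$. For $-1<w<0$ and for $1<w<\infty$ formula \eqref{graph} gives $q_1>0$. It remains to consider $w=-v$ with $1<v\le\infty$. Here $|q_1|\ge\delta v/(1+\delta^2v^2)$, so a point of $\Gamma$ can occur only for $v\ge4/\delta^2$.

For such $v$, either $q_1=0$ or $|q_2/q_1-1/3|\le\delta^2$. Moreover $\varphi$ is within $\delta/4$ of $\beta_j-\pi/2$, which is an odd multiple of $\pi/(2n)$ because $n$ is odd. The point of $\Gamma$ over such an angle has parameter in $[1/5,4/5]$ on its own arc. There $q_1\ne0$ and $q_2/q_1\ge1/3+1/9$. This proves the claim.

{\bf 2. A surface through $\Gamma$.} For every $p\in\Gamma$ we construct a polynomial $F_p$ on $\mathcal Y$ which vanishes on $\Gamma$ and satisfies $\partial F_p(p)\ne0$. It suffices to find a rational function, regular at $p$, which vanishes on the graphs passing through $p$ and has nonzero derivative along $\partial$ at $p$. Indeed, by the claim we can then clear denominators and multiply by the equations of the other graphs.

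If $p$ is an inner point of $C_j$, then $V_0(p)\ne0$, so by \eqref{reduced} the vector $\partial$ is not tangent to $C_j$. One of the two equations of the graph $\Gamma_j$ will do. If $p=p_j$, write $\Gamma_j$ and $\Gamma_{j-1}$ as $q=a(\varphi)$ and $q=\tilde a(\varphi)$, and take
\[
q_2-a_2-(q_1-a_1)\frac{\tilde a_2-a_2}{\tilde a_1-a_1}.
\]
By \eqref{slopes} the fraction is regular at $p$ with value $4/9$. The derivative of the function along $\partial$ is $4/3-8/9\ne0$.

By compactness, a finite sum $F=\sum F_p\,\partial F_p$ vanishes on $\Gamma$ and satisfies $\partial F=\sum(\partial F_p)^2>0$ there. Near $\Gamma$ the set $\Sigma=\{F=0\}$ is therefore an analytic surface transversal to $\partial$, and the analytic vector field
\[
W=V_0+U\partial,\qquad U=-\frac{V_0F}{\partial F},
\]
is tangent to it. The reduced curves of the rotated kinks lie in $\Sigma$ and have the form \eqref{reduced}. So they are trajectories of $W$.

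{\bf 3. A trajectory approaching $\Gamma$.} Use the time $\tau=\log(1/r)$, that is, the field $-W$. It runs along $C_j$ from $p_j$ to $p_{j+1}$. By \eqref{param}, $w$ behaves like $e^{\tau}$ near $w=0$, and $1-w$ behaves like $e^{-2\tau}$ near $w=1$. So each $p_j$ is a saddle on $\Sigma$. Choose coordinates $(\xi_1,\xi_2)$ near it in which $C_j$ and $C_{j-1}$ are the positive semiaxes. Then
\[
\frac{d\xi_1}{d\tau}=\xi_1(1+O(|\xi|)),\qquad\frac{d\xi_2}{d\tau}=-\xi_2(2+O(|\xi|)),
\]
and $d\varphi/d\tau$ is comparable to $\xi_1+\xi_2$ in a small positive quadrant.

Orient $\Sigma$ by means of $\partial$. The slopes \eqref{slopes} do not depend on $j$, so all the positive quadrants lie on the same side of $\Gamma$. Take a trajectory starting at $\tau=0$ very close to $\Gamma$ on this side. The following computation is the classical one for polycycles.

Suppose that at the time $\tau_k$ the trajectory enters, for the $k$th time, a fixed small box at a saddle, with $\xi_1=e^{-A_k}$. Inside the box $\xi_1$ grows and $\xi_2$ decays exponentially, so $\int|\xi|\,d\tau$ is bounded. Hence
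\[
\xi_1=e^{-A_k+(\tau-\tau_k)+O(1)},\qquad\xi_2=e^{-2(\tau-\tau_k)+O(1)}.
\]
The passage to the next box takes bounded time and changes the distance from $\Gamma$ by a bounded factor. Thus $A_{k+1}=2A_k+O(1)$ and $\tau_{k+1}-\tau_k=A_k+O(1)$. If the trajectory starts close enough to $\Gamma$, then for some $A>0$
\[
A_k=2^kA+O(1),\qquad\tau_k=2^kA+O(k).
\]

Between $\tau_k$ and $\tau_{k+1}$ the angle $\varphi$, lifted to $\R$, equals $k\pi/n+O(1)$. In the box, $\xi_1^{2/3}\xi_2^{1/3}$ is comparable to $e^{-2A_k/3}$ and lies between $\min\xi_i$ and $\max\xi_i$. Consequently, for all $\tau\ge0$,
\begin{equation}\label{close}
\operatorname{dist}\bigl((\varphi,q_1,q_2),\Gamma\bigr)\le Ce^{-\tau/4},\qquad\frac{d\varphi}{d\tau}\ge ce^{-3\tau/4}.
\end{equation}

This defines $\varphi(r)$. The functions $r^{2i}q_i$ tend to zero with $r$ and have differentials $r^{2i}d\varphi$. So the trajectory is the reduced curve of $\gamma$. On $\Gamma$ we have $|U|\le\delta$, and the derivative of $U$ along $W$ is bounded near $\Gamma$. This proves (a).

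Put $P=r^NF$ with $N$ even and large. It is a homogeneous polynomial on $G$. On the unit horizontal vector in the angular direction, $d(r^2)$ vanishes and $dP$ equals $r^{N-1}\partial F$. This proves (b).

{\bf 4. Proof of (c).} We may assume that $\rho$ is small. By \eqref{close} there is a kink $\omega$, rotated by some $\beta_j$ and suitably dilated, whose coordinates $(\varphi,q_1,q_2)$ at $r=\rho$ differ from those of $\gamma$ by $O(\rho^{1/4})$. By Gronwall's inequality for $W$, there is $\kappa_1>0$ such that they differ by $O(\rho^{\kappa_1})$ for $\rho^{1+\kappa_1}\le r\le\rho$. The derivative of either path with respect to $r$ is $e^{i\varphi}(1+iU)$, which is bounded. Hence
\[
\int_0^\rho|\gamma'(r)-\omega'(r)|\,dr\le C\rho^{1+\kappa_1}.
\]
Put $\kappa=\kappa_1/15$. The lengths of the two arcs differ by $O(\rho^{1+\kappa})$, and by (P3) the endpoints of their lifts are at distance $O(\rho^{1+\kappa})$. Append to $\eta$ a shortest path between these endpoints and apply Proposition \ref{ray}.
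\end{proof}

\subsection{Weak vanishing of null observables}
From now on ``null'' means null for $\gamma$.

\begin{lemma}\label{weak}
For every null observable $Z$ and every $k\ge1$ there exist $s$ and $C$ with the following property. If $\eta$ is $s$-equivalent to $\gamma$, $L\le2$, $0<b\le1$ and $|B(\eta)|\le b$, then for every smooth $1$-form $\alpha$ on $\mathbb C$
\[
\Bigl|\int_\eta Z\alpha\Bigr|\le Cb^k\sup|\nabla^k\alpha|.
\]
\end{lemma}

\begin{proof}
Write $(z_1,z_2)=(x,y)$. For words $I$ in the letters $1,2$ define $Z_\emptyset=Z$ and $Z_{Ii}=\int Z_I\,dz_i$. Take $s$ so large that the null observables $Z_I$ and $\int Z_I^2\,r\,dr$ with $|I|\le k$ vanish at $t=L$. After $k$ integrations by parts the lemma reduces to the estimate $|Z_I|\le Cb^k$ for $|I|=k$.

Put $a(t)=(t+b)^{1/2}$ and
\[
M_j=\max_{|I|=j}\max_t a|Z_I|,\qquad M_{-1}=\sup a|\dot Z|\le C.
\]
We prove that $M_j\le C_jbM_{j-1}$ for $j=k,k-1,\dots,0$. This gives $M_k\le Cb^{k+1}$, which is enough because $a\ge b^{1/2}$.

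Let $I$ and $t_0$ realize $M_j$, and let $\ell$ be a large multiple of $b$. Since $a$ increases, $|\dot Z_I|\le M_{j-1}/a(t_0)$ for $t\ge t_0$. If $t_0+\ell>L$, then $Z_I(L)=0$ gives $M_j\le\ell M_{j-1}$. So assume that $t_0+\ell\le L$.

Let $j=k$. Everywhere $|r\dot r|\le a^2$. By \eqref{clock}, $r\dot r\ge a^2/10$ outside $B(\eta)\cup[0,6b]$. So the identity $\int Z_I^2r\dot r\,dt=0$ implies
\[
\int a^2Z_I^2dt\le77bM_k^2.
\]
If $M_k>2\ell M_{k-1}$, then $a|Z_I|\ge M_k/2$ on $[t_0,t_0+\ell]$, and the same integral is at least $\ell M_k^2/4$. This is impossible for $\ell=400b$.

Let $j<k$ and $\ell\ge6b$. By \eqref{clock}, the increment of one of the coordinates $z_i$ over $[t_0,t_0+\ell]$ has absolute value at least $\ell/6$. Comparing the increment of $Z_{Ii}$ with $Z_I(t_0)$ times this increment, we get
\[
\ell M_j/6\le2M_{j+1}+\ell^2M_{j-1}\le2C_{j+1}bM_j+\ell^2M_{j-1}.
\]
For $\ell\ge24C_{j+1}b$ this yields $M_j\le12\ell M_{j-1}$.
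\end{proof}

\subsection{Competitors follow the spiral}

\begin{prop}\label{main}
There exist $s_0\ge15$ and $b_0,\kappa',c,C>0$ with the following property. Let $\eta$ be $s_0$-equivalent to $\gamma$, have length $L\le2$, and end with the arc $\gamma|_{[1/2,1]}$. If $0<b\le b_0$ and $|B(\eta)|\le b$, then
\[
L(\eta)\ge L(\gamma)+c|B(\eta)|-Cb^{1+\kappa'}.
\]
If $|B(\eta)|=0$, then $\eta$ is a reparameterization of $\gamma$.
\end{prop}

\begin{proof}
Put
\[
\epsilon=\frac{\kappa}{2(1+\kappa)},\qquad\rho=b^{1-\epsilon},\qquad\text{so that }\rho^{1+\kappa}=b^{1+\kappa/2}.
\]
We will choose an integer $J$, then $s_0$, and then $b_0$. Constants denoted by $C$ may depend on $J$ and $s_0$, but not on $\eta$, $b$ or the index $i$ below.

Let $R_i=2^{-i}$ for $1\le i\le i_*$, where $i_*$ is the last index with $R_i\ge\rho$. Note that $b/R_i\le b^\epsilon$ is small. Let $t_i$ be the last time at which $r=2^{-i}$, and put $T_i=[t_{i+1},t_i]$. By \eqref{clock},
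\[
R_i/2\le|T_i|\le2R_i,\qquad R_i/2\le r\le3R_i/2\ \text{ on }T_i,
\]
and $r(t)>2R_i$ for $t>5R_i$.

Along $\hat\eta$ consider the plane path
\[
c_i(t)=\bigl(r^2/R_i^2,\ P/R_i^N\bigr).
\]
Let $\zeta_i$ be its lift to $F_{2,J}$, and let $\ell_i$ be the lift of the path $(r^2/R_i^2,0)$. Put
\[
v_i(t)=R_i\,d\bigl(\ell_i(t),\zeta_i(t)\bigr),\qquad\nu=2\cdot J!.
\]

\begin{stat}\label{st1}
If $s_0$ is large enough in terms of $J$, then $v_i\le Cb$ on $T_i$ and $\int_{T_i}v_i^\nu dt\le Cb^{\nu+1}$.
\end{stat}

Indeed, for $t\le5R_i$ we have $d(e,\hat\eta(t))\le5R_i$. By homogeneity the speed of $c_i$ is at most $C/R_i$ there. So on this interval $v_i$ is $C$-Lipschitz and $v_i\le CR_i$.

Take the exponential coordinates of $\ell_i^{-1}\zeta_i$ in a basis of Lie monomials. Raise each coordinate of degree $l$ to the even power $\nu/l$, add the results, and multiply by $R_i^\nu$. By (P1) the function $Z^{(i)}$ so obtained is comparable to $v_i^\nu$. Up to powers of $R_i$, these coordinates are observables which do not depend on $i$. They are null, since $P=0$ on $\hat\gamma$. Hence $Z^{(i)}$ is a linear combination of finitely many fixed null observables, with coefficients at most $R_i^{-N\nu}$.

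Let $\chi\ge0$ be a smooth function supported in $(1/4,2)$ and equal to $1$ on $[1/2,3/2]$. Apply Lemma \ref{weak} to $\alpha=\chi(r/R_i)^\nu dr$, with $k$ such that $\epsilon k\ge N\nu+\nu+1$. This fixes $s_0$ and gives
\[
\Bigl|\int\chi(r/R_i)^\nu Z^{(i)}\dot r\,dt\Bigr|\le C(b/R_i)^kR_i^{-N\nu}\le Cb^{\nu+1}.
\]
The function $\chi(r/R_i)v_i$ is $C$-Lipschitz on $[0,L]$ and vanishes at $t=0$. So Lemma \ref{peak} with $f=\dot r$ proves Statement \ref{st1}.

\begin{stat}\label{st2}
If $J$ is large enough, then $d\bigl(\hat\eta(t),\hat\gamma(r(t))\bigr)\le C(v_i(t)+b^2)$ for $t\in T_i$ and $1\le i\le i_*$.
\end{stat}

To prove this, let $V_1,V_2$ be the horizontal vector fields on $O$ dual to $d(r^2)$ and $dP$. While it stays in $O$, the curve $\xi_i=\Delta_{1/R_i}\hat\eta$ is a trajectory of the system
\begin{equation}\label{system}
d\xi=V_1(\xi)\,dc^1+V_2(\xi)\,dc^2,
\end{equation}
driven by $c=c_i$. The curve $\Delta_{1/R_i}\hat\gamma$ is an integral curve of $V_1$ with parameter $r^2/R_i^2$. We move backwards in time from $t_1$. For the moment we assume that all points under consideration lie in a fixed small neighborhood of $\mathcal K$ with compact closure in $O$.

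For $t\in T_i$ choose a shortest plane path whose lift, after a left translation, joins $\zeta_i(t)$ to $\ell_i(t)$. Its length is $v_i(t)/R_i\le Cb/R_i$. Let $y_i(t)$ be the point to which this path drives \eqref{system} from $\xi_i(t)$. Then
\begin{equation}\label{shadow}
d\bigl(\xi_i(t),y_i(t)\bigr)\le Cv_i(t)/R_i.
\end{equation}
Put $e_i(t)=|y_i(t)-\Delta_{1/R_i}\hat\gamma(r(t))|$. The path $\eta|_{[0,t_1]}$ is $s_0$-equivalent to $\gamma|_{[0,1/2]}$. Hence $v_1(t_1)=0$ and $e_1(t_1)=0$.

Let $t,t'\in T_i$ and $t-b\le t'<t$. There are two ways to go from $\zeta_i(t)$ to $\ell_i(t')$:
\begin{itemize}
\item run $c_i$ backwards from $t$ to $t'$, and then follow the path chosen at $t'$;
\item follow the path chosen at $t$, and then a segment of the first axis.
\end{itemize}
These two paths are $J$-equivalent and have length at most $Cb/R_i$. By (P2), up to an error $O((b/R_i)^{J+1})$, the point $y_i(t')$ is the image of $y_i(t)$ under the flow of $V_1$ for the time $(r(t')^2-r(t)^2)/R_i^2$. The same flow carries the corresponding points of $\Delta_{1/R_i}\hat\gamma$ one to the other. Therefore
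\begin{equation}\label{step}
e_i(t')\le\bigl(1+\Lambda(t-t')/R_i\bigr)e_i(t)+C(b/R_i)^{J+1}.
\end{equation}
Here $\Lambda$ depends only on $V_1$ and $\mathcal K$, and \emph{not on $J$}.

Now compare two consecutive indices. The linear map $(c^1,c^2)\mapsto(4c^1,2^Nc^2)$ takes $c_i$ to $c_{i+1}$, and $\Delta_2$ transforms the trajectories of \eqref{system} accordingly. So $\Delta_2y_i(t_{i+1})$ and $y_{i+1}(t_{i+1})$ are reached from $\xi_{i+1}(t_{i+1})$ by $J$-equivalent paths of length at most $Cb/R_i$. By (P2),
\begin{equation}\label{jump}
e_{i+1}(t_{i+1})\le2^{15}e_i(t_{i+1})+C(b/R_i)^{J+1}.
\end{equation}

Each interval $T_i$ is crossed in at most $3R_i/b$ steps of length at most $b$. From \eqref{step} and \eqref{jump} we obtain
\[
e_i(t)\le C\,2^{\Lambda'i}(b/\rho)^J\le Cb^{\epsilon J-\Lambda'},
\]
where $\Lambda'$ does not depend on $J$. Choose $J$ so that $\epsilon J\ge\Lambda'+30$. Then $e_i(t)\le Cb^{30}$.

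Together with \eqref{shadow}, this shows that after each step $\xi_i$ is within $O(b^\epsilon)$ of $\mathcal K$. The next step involves only points within $O(b^\epsilon)$ of this one. So for small $b_0$ our temporary assumption holds throughout, by induction on the steps. By (P1), the distance from $y_i(t)$ to $\Delta_{1/R_i}\hat\gamma(r(t))$ is at most $Ce_i^{1/15}\le Cb^2$. Now \eqref{shadow} gives Statement \ref{st2}.

\medskip
It remains to compare the lengths. Put $D(t)=d(\hat\eta(t),\hat\gamma(r(t)))$ and $\kappa'=\min\{\epsilon/\nu,\kappa/2\}$. By the two Statements and H\"older's inequality,
\begin{equation}\label{mean}
\frac1{R_i}\int_{T_i}D\,dt\le C\bigl(b\,(b/R_i)^{1/\nu}+b^2\bigr).
\end{equation}
In particular there is $t_*\in T_{i_*}$ with $D(t_*)\le Cb^{1+\kappa'}$. Put $r_*=r(t_*)\le3\rho$. Append to $\eta|_{[0,t_*]}$ a shortest path from $\hat\eta(t_*)$ to $\hat\gamma(r_*)$ and apply Proposition \ref{spiral}(c). We get
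\begin{equation}\label{inner}
t_*\ge L(\gamma|_{[0,r_*]})+c\,|B(\eta)\cap[0,t_*]|-Cb^{1+\kappa'}.
\end{equation}

On $[t_*,L]$ let $\vartheta(t)$ be the polar angle of $\eta(t)$ minus that of $\gamma(r(t))$, chosen continuous and equal to zero for $t\ge t_1$. Since $D/r$ is small, $|\vartheta|\le CD/r$. Consider the form
\[
\alpha=\cos\psi(r)\,dr+r\sin\psi(r)\,d\varphi,
\]
which has norm $1$. Along $\eta$ it equals $dr/\cos\psi+r\sin\psi\,d\vartheta$, and the first term is the length element of $\gamma$. Integrate the second term by parts and use $|(r\sin\psi)'|\le C$. Summing \eqref{mean} over $i\le i_*$ we obtain
\[
\Bigl|\int_{t_*}^L\alpha(\dot\eta)\,dt-L(\gamma|_{[r_*,1]})\Bigr|\le CD(t_*)+C\int_{t_*}^L\frac Dr\,dt\le Cb^{1+\kappa'}.
\]
On $B(\eta)$ the velocity makes an angle greater than $\pi/3$ with the radial direction, while $|\psi|\le\pi/6$. So $\alpha(\dot\eta)\le\cos(\pi/6)$ there, and
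\begin{equation}\label{outer}
L-t_*\ge L(\gamma|_{[r_*,1]})+c\,|B(\eta)\cap[t_*,L]|-Cb^{1+\kappa'}.
\end{equation}
The sum of \eqref{inner} and \eqref{outer} is the required inequality.

If $|B(\eta)|=0$, then $r$ is strictly increasing and $b$ can be taken arbitrarily small. The two Statements give $D\equiv0$, so $\eta$ is a reparameterization of $\gamma$.
\end{proof}

\subsection{Final steps of the proof of Theorem \ref{th2}}
Let $T>0$ be small, and let $\eta_0$ be a shortest path which is $s_0$-equivalent to $\gamma|_{[0,T]}$. Then $L(\eta_0)\le L(\gamma|_{[0,T]})\le2T$. Let $\eta$ be $\eta_0$ followed by $\gamma|_{[T,1]}$. It is $s_0$-equivalent to $\gamma$, and $L(\eta)\le L(\gamma)\le2$. Moreover $B(\eta)\subset[0,2T]$, since $\dot r=\cos\psi>1/2$ along $\gamma$.

If $b=|B(\eta)|$ were positive, Proposition \ref{main} would give
\[
L(\eta)\ge L(\gamma)+cb-Cb^{1+\kappa'}>L(\gamma)
\]
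for small $T$, a contradiction. So $|B(\eta)|=0$, and $\eta_0$ is a reparameterization of $\gamma|_{[0,T]}$. Thus the lift of this arc is the unique minimizer between its endpoints in $F_{2,s_0}$.

After the dilation by $1/T$ we get a spiral on $[0,1]$, which has the required phase by Proposition \ref{spiral}(a). Finally, let $m\ge2$ and $s\ge s_0$. The orthogonal projection $\R^m\to\R^2$ takes $s$-equivalent paths to $s_0$-equivalent ones, and it strictly shortens every path from $0$ which leaves $\R^2$. So the same conclusion holds in $F_{m,s}$. \qed

\section{Consequences for singularities of minimizers}

Let a minimizer be defined on $[0,t_0]$, where $t_0$ is small, and let the notation be as in subsection 2.1. Put $\eta(t)=\int_0^tu$ and $\bar u(t)=\eta(t)/t$. Since $\bar u'=(u-\bar u)/t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{var}
\int_{t/2}^t|\bar u'|\le C\Exc([0,t]).
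\end{equation}

\begin{cor}\label{cor1}
The total variation of the mean control $\bar u$ on $[t,t_0]$ is at most $C(\log\log(1/t))^p$. Suppose that $m=2$ and that $\eta=re^{i\varphi}$ is a spiral with nondecreasing radius $r$. Then $r(t)\ge ct$ for small $t$, and the total variation of $\varphi$ on $[t,t_0]$ is at most $C(\log\log(1/t))^{s-1}$.
\end{cor}

\begin{proof}
The first assertion follows from \eqref{sum} and \eqref{var}. If $r$ is nondecreasing, then $\eta|_{[0,t]}$ is within $r(t)$ of a constant path. By (P3) and Lemma \ref{almost}, $1\le C(r(t)/t)^{1/s}+Ct^{1/s}$. So $|\bar u|\ge c$ for small $t$, and $|\dot\varphi|\le|\bar u'|/c$.
\end{proof}

For the spiral of Theorem \ref{th2} the total variation of $\varphi$ is comparable to $\log\log(1/t)$. By \eqref{var}, the sum in \eqref{sum} is then at least $c\log N$. Hence neither Theorem \ref{th1} nor Corollary \ref{cor1} holds with an exponent less than $1$ in the groups $F_{m,s}$, $s\ge s_0$. This minimizer has no derivative at its center, so it has no normal lift.

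Theorem \ref{th1} also gives a power rate in the theorem of \cite{MPV} on tangent lines, and shows that this rate holds at most scales.

\begin{cor}\label{cor2}
For every $\epsilon>0$ there is $\kappa>0$, depending only on $\epsilon$ and on the constants of Theorem \ref{th1}, such that for all large $N$
\[
\Exc(I_j)<2^{-\kappa N}
\]
for all but at most $\epsilon N$ of the indices $j\le N$.
\end{cor}

\begin{proof}
Take $A=\kappa N$ in Theorem \ref{th1}. There are at most $2C\kappa N\log^p(2+1/\kappa)$ exceptional indices.
\end{proof}

Consequently a curve whose excess at a point decays more slowly than every power of the scale is not a minimizer of any smooth structure. This excludes the case when $\eta$ traces the $C^1$ graph $y=x/\log(1/x)$. It also excludes the spirals with phases $(\log(1/r))^\alpha$, $0<\alpha<1$, and even the spiral with phase exactly $\log\log(1/r)$. A minimizing spiral has to turn in rare bursts, as ours does.

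The counting in section 3 leaves room for bursts which themselves consist of many bursts. This suggests the following.

\medskip
{\bf Conjecture.} \emph{For every $q$ there is a minimizing spiral in a Carnot group of rank $2$ whose phase is not $O((\log\log(1/r))^q)$.}

\end{document}
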